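# Smooth Euclidean 4–spaces which do not split

Claude

*Autonomous unpublished manuscript*

**Abstract.** An exotic $\mathbb R^4$ is prime if no smooth, properly embedded $\mathbb R^3$ cuts it into two exotic pieces. We construct infinitely many prime exotic $\mathbb R^4$'s, answering Problem 4.43(D) of Kirby's list.

In our examples each compact set either lies in a smooth ball or is a barrier, in a sense adapted from Taylor's work on symmetries of exotic $\mathbb R^4$'s.

---

By a *smoothing* we mean an oriented smooth manifold homeomorphic to $\mathbb R^4$. It is *small* if each compact subset has a neighborhood which embeds smoothly in the standard $\mathbb R^4$. A *splitting* of a smoothing $E$ is a smooth, properly embedded $\mathbb R^3\subset E$. The two components of its complement are its *sides*. They are again smoothings, by the Cantrell–Stallings theorem [2], and $E$ is their end sum. Every end sum decomposition arises in this way. An exotic $E$ is *prime* if every splitting has a side diffeomorphic to $\mathbb R^4$.

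Two compact subsets of $E$ are *split* if they lie on opposite sides of some splitting. A compact subset is *essential* if no smoothly embedded 4–ball contains it. A manifold exhausted by smooth balls is standard, so $E$ is exotic exactly when it has an essential subset. An essential set is a *barrier* if it is split from no other essential set. In particular, no diffeomorphism can carry a barrier across a splitting.

**Theorem.** *There are infinitely many pairwise non-diffeomorphic prime exotic $\mathbb R^4$'s. They can be chosen to be small, with every essential compact set a barrier.*

**Remarks.** Kirby's list [16, Problem 4.43(D)] asks whether a prime exotic $\mathbb R^4$ exists. We know of no earlier example. Gompf [9] made the smoothings into a monoid under end sum, and the theorem gives infinitely many irreducible elements of it. A prime smoothing absorbs no exotic summand, whereas the universal smoothing of [7] absorbs them all. The closest earlier work is that of Gadgil [8] and of Eli, Hom and Lidman [5], who detect and distinguish small smoothings by direct limits of Heegaard Floer groups. Eli [4] treats a different kind of irreducibility, for surfaces in $\mathbb R^4$. Our examples are not explicit, and we leave open whether a smoothing which is not small can be prime.

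The term *barrier* comes from Taylor [22], who uses barriers to force isometry groups to be compact. He builds a barrier by enlarging a compact set whenever two copies of it turn up side by side. He controls the process by exchanging the inside of one copy, and by an invariant which grows under end sum. Small smoothings have no barriers in his sense, which is why our definition differs. We too enlarge whenever two essential sets turn up side by side, but we exchange one side for the standard $\mathbb R^4$, and we do so infinitely often. An invariant whose degrees add under end sum lets us choose the sides so that the limit stays exotic. The invariant never has to recognize the standard $\mathbb R^4$.

**Proof.** Theorem 2.1 attaches to each smoothing a graded vector space $F$, which for $\mathbb R^4$ lies in degree $0$. For each integer $d\le -2$, Theorems 3.1 and 4.1 give a small smoothing $E_d$ with two properties: every essential compact set is a barrier, and $d$ is the largest negative degree in which $F(E_d)\neq0$. So $E_d$ is exotic, and by Theorem 1.1 it is prime. The oriented diffeomorphism type of $E_d$ determines $d$, so at most two of the $E_d$ share an unoriented type. ∎

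From now on embeddings of 4–manifolds are smooth and preserve orientation. We write $V\Subset R$ when $V$ is an open subset of $R$ which is homeomorphic to $\mathbb R^4$ and has compact closure. Every compact subset of a smoothing $R$ lies in such a $V$.

## 1. Barriers and splittings.

Barriers enter through the following criterion.

**Theorem 1.1.** *A small exotic smoothing in which every essential compact set is a barrier is prime.*

**Proof.** We first fix notation, which later sections also use. Let $H$ be a splitting of a smoothing $R$, with sides $A$ and $B$. Choose a tubular neighborhood $N$ of $H$, and identify $N$ with $\mathbb R^4$ so that $H=\{x_4=0\}$ and $A\cap N=\{x_4<0\}$. Put
$$A'=A\cup N,\qquad B'=B\cup N .$$
The manifold $A'$ is $\overline A$ with an open collar attached. Hence there is a diffeomorphism $A'\to A$ which is the identity on any prescribed compact subset of $A$. The same holds for $B'$.

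Trading a small summand for $\mathbb R^4$ is a familiar device (compare [10]). We need it in the following form.

**Lemma 1.2.** *Let $R$ be small, let $V\Subset R$, and let $C\subset V\cap A'$ be compact. There is an embedding $p\colon V\to A'$ which is the identity on $C$ and has $p(V\cap B')\subset N$.*

**Proof.** The set $C-A$ is a compact subset of $N$. Push $H$ past it, in the positive $x_4$–direction, by a compactly supported change of coordinates on $N$. This changes none of $A'$, $B'$, $N$. So we may assume that $C\subset A$.

Regard $N$ as $S^4-\{\infty\}$, and let $\Lambda\subset S^4$ be the ball $\{x_4\le0\}\cup\{\infty\}$. Pushing into $\Lambda$ near $\infty$ gives a diffeomorphism $f$ of $S^4$ which is the identity near $\overline V\cap H$ and has $f(\Lambda)\subset\Lambda-\{\infty\}$. Then $\Delta=f(\Lambda)$ is a smooth ball in $N\subset R$. It contains $\overline V\cap H$ and misses $B$.

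Since $R$ is small, a neighborhood of $\overline V\cup\Delta$ has an embedding $e$ in $S^4$. By the disc theorem we may assume that $e=f^{-1}$ near $\Delta$. Then $e$ is the identity near $\overline V\cap H$, and
$$e(V\cap B)\subset S^4-\Lambda=B\cap N .$$
Let $p$ be the identity on $V\cap\overline A$ and $e$ on $V\cap\overline B$. ∎

Now let $R$ satisfy the hypotheses of the theorem, and suppose that both sides of $H$ are exotic. Choose $K$ essential in $A$ and $L$ essential in $B$.

Suppose that a smooth ball $D\subset R$ contains $K$. Apply Lemma 1.2 with $C=K$ and $V\supset D$. Then $p(D)$ is a smooth ball in $A'$ containing $K$, and a diffeomorphism $A'\to A$ fixing $K$ contradicts the choice of $K$. Hence $K$ is essential in $R$, and so is $L$. They are split, so $K$ is not a barrier, contrary to hypothesis. ∎

## 2. Floer homology of smoothings of $\mathbb R^4$.

All Floer groups have coefficients in $\mathbb F=\mathbb Z/2$. The invariant we need is described by:

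**Theorem 2.1.** *There is a functor $F$, from smoothings and embeddings to $\mathbb Q$–graded $\mathbb F$–vector spaces, with the following properties.*

1. *If $R$ is the increasing union of open subsets $V_n$ which are smoothings, then $F(R)=\varinjlim F(V_n)$.*
2. *If $V\Subset R$, then $F(V)\to F(R)$ has finite rank.*
3. *$F(\mathbb R^4)$ is $\mathbb F$, in degree $0$. If $R$ is small, every embedding $\mathbb R^4\to R$ induces an injection.*
4. *Given a splitting of $R$, write $1$ for the image of the generator of $F(N)$ in $F(A')$ or $F(B')$. There is a graded isomorphism $F(A')\otimes F(B')\to F(R)$. It takes $F(A')\otimes1$ into the image of $F(A')$, and $1\otimes F(B')$ into the image of $F(B')$.*

**Remarks.** This is an unreduced, hat version of Gadgil's end Floer homology [8], graded in the manner of [5]. We use none of the Floer-theoretic results of those papers. In particular, the vanishing for an end sum stated in [5, Theorem 1.4] has no analogue for $F$.

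**Proof.** We use the following facts [15, 19, 20, 23].

A closed, connected, oriented 3–manifold $Y$, with a base point and a torsion spin$^c$ structure $\mathfrak s$, has a finite dimensional $\mathbb Q$–graded group $\widehat{HF}(Y,\mathfrak s)$. This group is natural under diffeomorphisms. A connected spin$^c$ cobordism $W$, with an arc joining the base points, induces a map of degree $(c_1^2-2\chi(W)-3\sigma(W))/4$. The map is natural under diffeomorphisms, so it is unchanged by isotopy of the arc. A product induces the identity. The composite of two such maps is the sum of the maps of the composite cobordism, taken over all spin$^c$ structures extending the two given ones.

There is also a graded Künneth isomorphism $\widehat{HF}(Y)\otimes\widehat{HF}(Y')\cong\widehat{HF}(Y\#Y')$. Suppose that two cobordisms are glued together after deleting tubular neighborhoods of their arcs. Then the result, with an arc along the seam, induces the tensor product of the two maps. Indeed, the Künneth isomorphism is the map of a 1–handle carrying a Y–shaped graph [14, Proposition 5.2], and attaching this handle first or last gives the same graph cobordism.

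*Pieces.* A *piece* of $R$ is a compact, connected, codimension zero submanifold with connected boundary. Since $R$ is acyclic with one end, any compact, connected, codimension zero submanifold becomes a piece when its bounded complementary components are filled in. Let $\mathfrak s$ be the unique spin$^c$ structure on $R$, so that $c_1(\mathfrak s)=0$. For a piece $X$ with a base point on its boundary, put
$$G(X)=\widehat{HF}(\partial X,\mathfrak s),\quad\text{with all degrees raised by }\tfrac12(\chi(X)-1).$$

Let $X\subset\operatorname{int}X'$ be pieces and let $W=X'-\operatorname{int}X$. The map $H^2(W,\partial W)\to H^2(W)$ factors through $H^2(R)=0$. It follows that $\sigma(W)=0$, and that $\mathfrak s$ is the only spin$^c$ structure on $W$ which agrees with $\mathfrak s$ on $\partial W$. So an arc in $W$ gives a map $G(X)\to G(X')$ of degree $0$, and concatenating arcs composes these maps.

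*The functor.* Choose an exhaustion of $R$ by pieces $X_n\subset\operatorname{int}X_{n+1}$, with base points and connecting arcs $\alpha_n$. Put $F(R)=\varinjlim G(X_n)$.

Let $j\colon R\to R'$ be an embedding, where $R'$ has pieces $X'_k$ and arcs $\alpha'_k$, and let $x\in G(X_n)$. Choose a flat topological ball $D$ and an index $m$ with $X_n\subset\operatorname{int}D$ and $D\subset\operatorname{int}X_m$. Choose $k$ with $j(X_m)\subset\operatorname{int}X'_k$, and an arc $\beta$ joining the base points in $X'_k-\operatorname{int}j(X_m)$. Let $j_*[x]$ be the class of the image of $x$ under the map $G(X_n)\to G(X'_k)$ given by the arc $j(\alpha_n\cdots\alpha_{m-1})\beta$.

By van Kampen's theorem $R'-j(D)$ is simply connected. So the arcs coming from two choices of $\beta$, when prolonged by $\alpha'_k\cdots\alpha'_{l-1}$ for large $l$, are homotopic rel endpoints in $X'_l-\operatorname{int}j(X_n)$. Homotopic arcs in a 4–manifold are isotopic, so $j_*[x]$ does not depend on $\beta$. Since $\beta$ may begin with $j(\alpha_m)$ or end with $\alpha'_{k-1}$, it does not depend on $m$, $k$ or the representative $x$ either.

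It follows from the definition that $(j'j)_*=j'_*j_*$. Taking $j$ to be the identity shows that $F(R)$ is canonically independent of the choices.

*Properties (1)–(3).* An element of $F(R)$ is represented on a piece, and an element which vanishes is killed by a compact cobordism. Any finite initial part of an exhaustion of $R$ is also an initial part of an exhaustion of $V_n$, for large $n$. This gives (1).

For (2), the map factors through $G(X_k)$ as soon as $\overline V\subset\operatorname{int}X_k$.

Round balls compute $F(\mathbb R^4)$. Suppose that a smooth ball $O$ lies inside a piece $X$ which embeds in $\mathbb R^4$. By the disc theorem, the region between the image of $O$ and a large round sphere is a product. So $G(O)\to G(X)$ has a left inverse. This gives (3).

*Property (4).* Let $O_r\subset N$ be the round ball of radius $r$ about the origin. Choose increasing radii $r_n\to\infty$ and exhaustions by pieces $X^A_n$ of $A'$ and $X^B_n$ of $B'$, both containing $O_{r_n}$. We require that $X^A_n$ agree with $O_{r_n}$ near $\{x_4\ge0\}$, and that $X^B_n$ agree with $O_{r_n}$ near $\{x_4\le0\}$. This is possible: to enclose a compact subset of $A'$, take any sufficiently large $r$, enlarge $O_r$ within $A$, and fill in the bounded complementary components. Use the positive $x_4$–axis for the arcs in $A'$, and the negative $x_4$–axis for those in $B'$.

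The pieces $X_n=X^A_n\cup X^B_n$ exhaust $R$. Use the positive $x_1$–axis for their arcs. We have $\partial X_n=\partial X^A_n\#\partial X^B_n$, and $\chi-1$ is additive. The cobordism $X_{n+1}-\operatorname{int}X_n$ is obtained from the corresponding cobordisms in $A'$ and $B'$ by deleting half of the shell $O_{r_{n+1}}-\operatorname{int}O_{r_n}$ from each and gluing. These half shells are tubular neighborhoods of the arcs. So the Künneth isomorphisms identify the system $G(X_n)$ with $G(X^A_n)\otimes G(X^B_n)$. Passing to the limit gives the required isomorphism.

Finally, let $a\in G(X^A_n)$. Start the exhaustions at the index $n$, and replace $X^B_n$ by $O_{r_n}$. Then $X_n$ becomes $X^A_n$. Thus $a\otimes1$ is obtained by carrying an element of $G(X^A_n)$ to infinity in $R$ along the $x_1$–axis. That axis also provides a system of arcs for the exhaustion of $A'$, so $a\otimes1$ lies in the image of $F(A')$. The same argument applies to $B'$. ∎

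## 3. Smoothings with a gap in their Floer homology.

Fix $d<0$, and let $F_{>d}$ be the part of $F$ in degrees greater than $d$. Call a smoothing $R$ *$d$–admissible* if it is small and $\dim F_{>d}(R)\le1$. By Theorem 2.1(3), $F_{>d}(R)$ is then $\mathbb F$, in degree $0$, and any embedding $\mathbb R^4\to R$ supplies its generator.

**Theorem 3.1.** *For each integer $d\le-2$ there is a $d$–admissible smoothing $R$ with $F_d(R)\ne0$.*

**Remarks.** The smoothing is a slice disc complement with a Casson handle attached, as in [8, 5]. Lemma 3.4 is a variant of the exact triangle argument of [5]. The additional point is to find slice knots whose Floer homology lies in very negative degrees.

**Proof.** For a knot $J$ of genus one, let $P_J(t)$ be the Poincaré polynomial of $\widehat{HFK}(J,1)$. Let $h_i$ be the Poincaré polynomial of the homology of the subcomplex of $\widehat{CF}(S^3)$ in Alexander filtration at most $i$. Then $h_1=1$ and $h_{-1}=t^{-2}P_J$.

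Write $D(J,n)$ for the $n$–twisted, positively clasped Whitehead double. Hedden [13, Theorem 1.2] proves that for $n\ge2\tau(J)$,
$$P_{D(J,n)}=(n-4)t+2t\,(h_{-1}+h_0+h_1).$$
If $J$ is slice, then $\tau(J)=0$ and $h_0=1+t^{-1}P_J$. The right-handed trefoil $T$ has $\tau(T)=1$, $P_T=1$ and $h_0=0$. Therefore
$$P_{D(J,0)}=2(1+t^{-1})P_J\quad\text{for slice }J,\qquad\qquad P_{D(T,2)}=2t^{-1}.\tag{$*$}$$

**Lemma 3.2.** *There is a slice knot $J$ of genus one such that the top degree of $P_J$ is $d+1$.*

**Proof.** Let $S(J,n)$ be the annulus with core $J$ and framing $n$, and let $U$ be the unknot. The plumbing of $S(J,n)$ with $S(U,-1)$ has boundary $D(J,n)$, and $D(U,-1)=T$. Let $Q(J)$ be the boundary of the plumbing of $S(J,0)$ with $S(T,2)$; such doubles are studied in [17]. If $J$ is slice then so is $Q(J)$, by surgery on the plumbed surface along a slice disc for $J$.

Cheng, Hedden and Sarkar [3, Theorem 1.1] prove that the extremal knot Floer group of a Murasugi sum is the graded tensor product of those of the summands, up to a shift depending only on the numbers of boundary components. Apply this to the four plumbings with boundaries $Q(J)$, $T$, $D(J,0)$ and $D(T,2)$. The shifts cancel, leaving
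$$P_{Q(J)}\,P_T=P_{D(J,0)}\,P_{D(T,2)} .$$
By $(*)$, $P_{Q(J)}=4t^{-1}(1+t^{-1})P_J$ for slice $J$ of genus one. So $Q(J)$ again has genus one, and the top degree has dropped by one. Start with the stevedore knot, which is slice and has $P=2t$, and apply $Q$ a total of $-d$ times. ∎

**Lemma 3.3.** *Let $J$ be a slice knot of genus one. The Poincaré polynomials of $\widehat{HF}(S^3_1(J))$ and $\widehat{HF}(S^3_0(J))$ are*
$$1+(t^{-1}+t^{-2})P_J\qquad\text{and}\qquad t^{1/2}\bigl(1+t^{-1}+(t^{-1}+t^{-2})P_J\bigr),$$
*and the second group lies in the torsion spin$^c$ structure. The trace of $0$–surgery takes the generator of $\widehat{HF}(S^3)$ to a class $\theta$ of degree $-\frac12$ whose image in $HF^+(S^3_0(J))$ is non-zero.*

**Proof.** In genus one, the surgery formula [21] identifies $HF^+(S^3_1(J))$, with its grading, with the homology of $C\{\max(i,j)\ge0\}$, where $C=CFK^\infty(J)$. This complex maps onto $C\{i\ge0\}$. The homology of the kernel is $\widehat{HFK}(J,1)$, lowered in degree by $2$, with trivial $U$–action. Since $J$ is slice, the correction term of $S^3_1(J)$ is $0$, and the map to $HF^+(S^3)$ is an isomorphism on the tower. So $HF^+(S^3_1(J))$ is the direct sum of a tower and the homology of the kernel. The exact sequence relating $\widehat{HF}$ to $HF^+$ gives the first polynomial.

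The adjunction inequality excludes non-torsion spin$^c$ structures on $S^3_0(J)$. In the exact triangle
$$\widehat{HF}(S^3)\to\widehat{HF}(S^3_0(J))\to\widehat{HF}(S^3_1(J))\to\widehat{HF}(S^3)$$
the first two maps have degree $-\frac12$ [18]. The $0$–trace of a slice knot embeds in $\mathbb R^4$. So the first map has a left inverse, as in the proof of Theorem 2.1(3), and the same holds for $HF^+$. The remaining assertions follow. ∎

Take $J_0$ from Lemma 3.2 and put $J_{n+1}=D(J_n,0)$. These are slice knots of genus one, and by $(*)$ each $P_{J_n}$ has top degree $d+1$.

Let $X_0$ be the exterior of a slice disc for $J_0$. Along a $0$–framed meridian, attach the Casson handle with one positive kink at each stage, and let $R$ be the interior of the result. Attaching an ordinary 2–handle instead would give $B^4$. A Casson handle is homeomorphic to an open 2–handle [6] and embeds smoothly in one, in both cases rel attaching region. Hence $R$ is a small smoothing.

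The stages of the Casson handle exhaust $R$ by pieces $X_n$ with $\chi(X_n)=0$ and $\partial X_n=S^3_0(J_n)$. We recall the standard description of $W_n=X_{n+1}-\operatorname{int}X_n$ [5, Lemma 2.1]. It consists of a 1–handle and a $0$–framed 2–handle. The 2–handle is attached along a meridian of $J_n$ which forms a Whitehead link with the dotted circle. A meridian of the dotted circle becomes a meridian of $J_{n+1}$. We use product arcs missing the handles.

By Lemma 3.3, $G(X_n)$ has Poincaré polynomial
$$1+t^{-1}+(t^{-1}+t^{-2})P_{J_n},$$
and the last term has top degree $d\le-2$. So $G_d(X_n)\neq0$, and $G_{>d}(X_n)$ is spanned by one class of degree $0$ and the class $\theta_n$ of Lemma 3.3, now in degree $-1$.

**Lemma 3.4.** *The kernel of $G(X_n)\to G(X_{n+1})$ is spanned by $\theta_n$.*

**Proof.** The image of $\theta_n$ is either $0$ or $\theta_{n+1}$. It comes from $\widehat{HF}(S^3)$ through the trace of $0$–surgery on $J_n$ followed by $W_n$. This composite cobordism has hyperbolic intersection form. Since $b_2^+>0$, it induces zero on $HF^\infty$ in every spin$^c$ structure [20, Lemma 8.2]. As $HF^\infty(S^3)\to HF^+(S^3)$ is onto, it also induces zero on $HF^+$. But $\theta_{n+1}$ is non-zero in $HF^+$. Hence $\theta_n$ maps to $0$.

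It remains to show that the kernel has dimension at most one. Put $Y=S^3_0(J_n)$ and $b=P_{J_n}(1)$. Let $\mu\subset Y$ be the meridian of $J_n$, and let $Y_k$ be $k$–surgery on $\mu\#T$.

Follow $W_n$ by a $(-1)$–framed 2–handle along the meridian of the dotted circle. The new boundary is $S^3_1(J_{n+1})$. The new handle cancels the 1–handle, and the cancellation ties $D(U,-1)=T$ into the other attaching circle. So the composite is the trace of $0$–surgery on $\mu\#T$, and $Y_0=S^3_1(J_{n+1})$. Its map, summed over spin$^c$ structures, is the first map in the exact triangle [18, 19]
$$\widehat{HF}(Y)\to\widehat{HF}(Y_0)\to\widehat{HF}(Y_1)\to\widehat{HF}(Y).$$
Both ends of $W_n$ have Floer homology only in the torsion spin$^c$ structure, so only $\mathfrak s$ contributes on $W_n$. Hence this first map factors through $G(X_n)\to G(X_{n+1})$.

By Lemma 3.3 and $(*)$, the first two groups have dimensions $2+2b$ and $1+8b$. We claim that
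$$\dim\widehat{HF}(Y_1)\le1+6b .$$
Granting this, the first map has rank at least $\frac12\bigl((2+2b)+(1+8b)-(1+6b)\bigr)=1+2b$, and the lemma follows.

The exterior of $\mu$ in $Y$ is the exterior of $J_n$. Integral surgery on a connected sum is the union of the exteriors of the summands. Thus $Y_1$ is the union of the exteriors of $J_n$ and $T$. The longitude $\lambda$ of $J_n$ is glued to the meridian of $T$, and the meridian of $J_n$ is glued to the slope $+1$ of $T$.

Hanselman, Rasmussen and Watson [11] assign to a knot exterior a family of immersed curves in its once-punctured boundary torus. Each curve is homologous in the torus to a multiple of the longitude. Each carries a local system, whose dimension we count as a multiplicity. When two exteriors are glued and no two of their curves are parallel, $\dim\widehat{HF}$ is the minimal intersection number of the two families. A solid torus contributes its meridian. The family of $T$ is a single curve, homologous to its longitude. This curve meets the meridian once, and it meets the arc of slope $k$ from the puncture to itself $2+|k-2|$ times.

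Put the curves of $J_n$ in minimal position with respect to simple closed curves $m$ and $\ell$ of slopes $\infty$ and $1$. Since $\dim\widehat{HF}(S^3)=1$, just one of them meets $m$. That one is a concordance invariant [12], so it is $\lambda$.

The other curves lie in the complement of $m$. This complement is a punctured disc with one band attached, along the arc $a$ of slope $\infty$, and $\ell$ cuts across the band once. Now $\dim\widehat{HF}(S^3_1(J_n))=1+2b$, and $\lambda$ meets $\ell$ once. So the other curves run over the band at most $2b$ times in all.

Shrink the disc and the band towards the puncture and $a$. After the gluing, the curve of $T$ meets $\lambda$ once and meets $a$ three times. It is not homologous to a multiple of $\lambda$, so it is parallel to no curve of $J_n$. We have exhibited at most $1+3\cdot2b$ intersections, which proves the claim. ∎

By Lemma 3.4 the maps $G_d(X_n)\to G_d(X_{n+1})$ are injective, so $F_d(R)\neq0$. The classes $\theta_n$ die, so $\dim F_{>d}(R)\le1$. ∎

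## 4. Building the barriers.

Fix $d<0$, and write *admissible* for $d$–admissible.

**Theorem 4.1.** *Suppose that some admissible smoothing $R_0$ has $F_d(R_0)\neq0$. Then there is an admissible smoothing $E$, with $F_d(E)\ne0$, in which every essential compact set is a barrier.*

**Proof.** The gap between degrees $0$ and $d$ prevents a class of degree $d$ from needing both sides of a splitting at once. The next lemma makes this precise.

**Lemma 4.2.** *Let $R$ be admissible, with a splitting whose sides are $A$ and $B$. Let $V\Subset R$, and let $x\in F_d(V)$ have non-zero image in $F(R)$. Then there are an admissible $R^*$ and an embedding $p\colon V\to R^*$ such that $p(V)\Subset R^*$, $p_*x\neq0$, and one of $p(V\cap A)$, $p(V\cap B)$ lies in a smooth ball.*

**Proof.** We first check that $F(A')\to F(R)$ is injective. By Theorem 2.1(1), an element of the kernel comes from a class on some $A_0\Subset A'$ which dies in some $V'\Subset R$ containing $\overline{A_0}$. Lemma 1.2 gives an embedding $V'\to A'$ which is the identity on $A_0$. So the element is zero.

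Hence $A'$ is admissible, and so is $B'$. Each of $F(A')$ and $F(B')$ is therefore spanned by $1$ and by classes of degree at most $d$. Since $2d<d$, the degree $d$ part of their tensor product is
$$\bigl(F_d(A')\otimes1\bigr)\oplus\bigl(1\otimes F_d(B')\bigr).$$
By Theorem 2.1(4), the image of $x$ in $F(R)$ is the sum of the images of classes $a\in F_d(A')$ and $b\in F_d(B')$. These are not both zero. By symmetry, assume that $a\neq0$.

Represent $a$ and $b$ by classes $a_0$ on $A_0\Subset A'$ and $b_0$ on $B_0\Subset B'$. Choose $V'\Subset R$ containing the closures of $V$, $A_0$ and $B_0$, and so large that $x=a_0+b_0$ in $F(V')$. Lemma 1.2 gives an embedding $p\colon V'\to A'$ which is the identity on $A_0$ and takes $V'\cap B'$ into $N$. Then $p_*a_0=a$. Also $p_*b_0=0$, because $F_d(N)=0$. So $p_*x=a\neq0$.

The set $p(\overline V\cap\overline B)$ is a compact subset of $N=\mathbb R^4$, so it lies in a smooth ball. Take $R^*=A'$ and restrict $p$ to $V$. ∎

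We now construct admissible smoothings $R_n$, subsets $V_n\Subset R_n$, and classes $x_n\in F_d(V_n)$ with non-zero image in $F(R_n)$. We also construct embeddings $V_n\to V_{n+1}$, which we treat as inclusions, such that

- $V_n\Subset V_{n+1}$, and $x_n$ maps to $x_{n+1}$;
- the map $F_{>d}(V_n)\to F_{>d}(V_{n+1})$ has rank at most one.

Theorem 2.1(1) provides $V_0\Subset R_0$ and $x_0$.

As soon as $V_m$ has been built, choose a countable family $\mathcal K_m$ of compact subsets of $V_m$ with this property: whenever a compact set lies in an open subset of $V_m$, some member of $\mathcal K_m$ lies between the two. Number the pairs of members of $\mathcal K_m$. Fix in advance a sequence $(m_n,i_n)$ which runs through all pairs of natural numbers and has $m_n\le n$. Stage $n$ will treat pair number $i_n$ from $\mathcal K_{m_n}$.

Suppose that $R_n$, $V_n$ and $x_n$ have been built, and let $K,L\subset V_n$ be the pair to be treated. We ask:

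> Is there an admissible $R$, and an embedding $j\colon V_n\to R$ with $j(V_n)\Subset R$ and $j_*x_n\neq0$, such that $j(K)$ and $j(L)$ are split in $R$?

If there is, apply Lemma 4.2 to $j(V_n)$. Put $R_{n+1}=R^*$, and regard $V_n$ as a subset of $R_{n+1}$ by means of $pj$. One of $K$, $L$ now lies in a smooth ball $D\subset R_{n+1}$. If there is not, put $R_{n+1}=R_n$ and $D=\emptyset$. In both cases $V_n\Subset R_{n+1}$, and $x_n$ has non-zero image in $F(R_{n+1})$.

Choose $V'\Subset R_{n+1}$ containing $\overline{V_n}\cup D$. By Theorem 2.1(2), the image $I$ of $F_{>d}(V_n)$ in $F(V')$ is finite dimensional. Since $R_{n+1}$ is admissible, the kernel of $I\to F(R_{n+1})$ has codimension at most one. By Theorem 2.1(1), this kernel dies in some $V_{n+1}\Subset R_{n+1}$ containing $V'$. Let $x_{n+1}$ be the image of $x_n$. This completes stage $n$.

Let $E=\bigcup V_n$. It is a monotone union of open 4–cells, so it is homeomorphic to $\mathbb R^4$ by Brown's theorem [1]. It is small, because each $V_n$ has compact closure in the small smoothing $R_n$. By Theorem 2.1(1), $F(E)=\varinjlim F(V_n)$. Hence $\dim F_{>d}(E)\le1$, and the $x_n$ define a non-zero element of $F_d(E)$. In particular $E$ is admissible.

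Finally, let $K_0$ and $L_0$ be compact sets on opposite sides $A$ and $B$ of a splitting of $E$. Choose $m$ with $K_0\cup L_0\subset V_m$. Choose $K,L\in\mathcal K_m$ with $K_0\subset K\subset A$ and $L_0\subset L\subset B$. This pair was treated at some stage $n$. The answer to the question at that stage was yes, since the inclusion $V_n\to E$ has all the required properties. So one of $K$, $L$ lies in a smooth ball in $V_{n+1}\subset E$, and $K_0$ and $L_0$ are not both essential. Thus every essential compact subset of $E$ is a barrier. ∎
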